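\documentclass[11pt]{article}
\usepackage[top=0.75in, bottom=1in, left=3cm, right=3cm]{geometry}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\EE}{\operatorname{E}}
\newcommand{\MNA}{\operatorname{M}^{\operatorname{NA}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
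\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar\partial}

\begin{document}
\title{\textbf{K-energy for the K\"ahler--Yang--Mills equations: Existence on every polarized manifold, uniqueness and semistability}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every polarized manifold of dimension at least two carries a stable vector bundle for which the K\"ahler--Yang--Mills equations have a smooth solution. The K\"ahler metrics of these solutions are $C^0$-dense in the class of the polarization. Thus coupling to a vector bundle removes every obstruction to constant scalar curvature, which the coupled cscK system cannot do. The polarized manifold is K-semistable if and only if the total charge of the solution can be made arbitrarily small. For a fixed bundle over any compact K\"ahler manifold and a positive coupling constant, we show that solutions minimize the K-energy of the system and are unique up to automorphisms. We also compute the slopes of this K-energy and deduce a K-semistability condition.
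\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

A polarized manifold admits a constant scalar curvature K\"ahler (cscK for short) metric precisely when it satisfies a uniform version of K-stability \cite{CC,Li,BJ,DZ,Tru}. Many manifolds fail this condition in every K\"ahler class. One way to look for canonical metrics on them is to couple the metric to further fields. Hultgren and Witt Nystr\"om \cite{HWN} coupled several K\"ahler metrics through their Ricci forms, and Hultgren \cite{Hul} found a Fano manifold which has such coupled metrics but no K\"ahler--Einstein metric. Datar and Pingali \cite{DP} extended the system to arbitrary classes:
\begin{equation}\label{ccscK}
\frac{\omega_0^n}{[\omega_0]^n}=\cdots=\frac{\omega_m^n}{[\omega_m]^n},\qquad S_{\omega_0}-\Lambda_{\omega_0}\sum_{i=0}^m\omega_i=\text{constant}.
\end{equation}
Futaki and Shi \cite{FS1} proved that the K-energy of \eqref{ccscK} is convex, computed its slopes along test configurations, and deduced that solutions force a semistability condition. They treat coercivity in \cite{FS2}.

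Can coupling remove the obstructions altogether? For \eqref{ccscK} it cannot. If $h^{1,1}=1$, the first equations make all $\omega_i$ proportional, and the last one says that $\omega_0$ is cscK. So Tian's deformations of the Mukai--Umemura threefold \cite{Tian97} carry no solution of \eqref{ccscK} for any choice of classes.

The moment map and the K-energy of \eqref{ccscK} are modelled on those of an older system, due to \'Alvarez-C\'onsul, Garcia-Fernandez and Garc\'ia-Prada \cite{AGG}. Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq2$, let $\alpha$ be a K\"ahler class, and put $V=\alpha^n$. Let $E$ be a holomorphic vector bundle of rank $r$ and put $\kappa=c_1(E)\cdot\alpha^{n-1}/(rV)$. For a Hermitian metric $H$ on $E$ with Chern curvature $F_H$, write $R_H=\frac{\sqrt{-1}}{2\pi}F_H$. The \textit{K\"ahler--Yang--Mills equations} (KYM for short) with coupling constant $a>0$ ask for a K\"ahler metric $\omega\in\alpha$ and a metric $H$ such that
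\begin{equation}\label{KYM}
\Lambda_\omega(R_H-\kappa\omega\Id)=0,\qquad S_\omega-a\,|R_H-\kappa\omega\Id|^2=\text{constant}.
\end{equation}
The mean value of $a|R_H-\kappa\omega\Id|^2$ is the topological number
\begin{equation}\label{charge}
Q=\frac{a\,n(n-1)}{V}\,\delta(E,\alpha)\cdot\alpha^{n-2},\qquad \delta(E,\alpha):=2\kappa\,c_1(E)\alpha-2\ch_2(E)-r\kappa^2\alpha^2 .
\end{equation}
We call $Q$ the \textit{charge} of the solution. Our main result is that for this system the answer to the question is yes.

\begin{theorem}\label{thm:exist}
Let $(X,L)$ be any polarized manifold of dimension $n\geq2$. Then there are a stable vector bundle $E$ with trivial determinant and a constant $a>0$ such that \eqref{KYM} has a smooth solution in the class $c_1(L)$. Moreover, as $E$ and $a$ vary, the K\"ahler metrics of these solutions are $C^0$-dense among all K\"ahler metrics in $c_1(L)$.
\end{theorem}

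Nothing is assumed on $\Aut(X)$, on the Futaki invariant or on the K-stability of $(X,L)$. Instability only affects how much charge is needed.

\begin{corollary}\label{cor:semi}
A polarized manifold $(X,L)$ of dimension $n\geq2$ is K-semistable if and only if, as $E$ and $a$ vary, \eqref{KYM} has solutions in $c_1(L)$ of arbitrarily small charge.
\end{corollary}

Once the bundle and the coupling constant are fixed, the solution is canonical. The next two theorems hold in every K\"ahler class. They concern the K-energy $\cM_a$ of \eqref{KYM}, which is recalled in Definition \ref{def:K}.

\begin{theorem}\label{thm:unique}
Let $(\omega,H)$ be a solution of \eqref{KYM} on $(X,\alpha,E)$ with $a>0$. Then\\
$(\mathrm i)$ $(\omega,H)$ minimizes $\cM_a$ among all pairs of smooth metrics;\\
$(\mathrm{ii})$ if $(\omega',H')$ is another solution with the same $a$, there are $g\in\Aut_0(X)$ and an isomorphism $E\simeq g^*E$ such that $\omega'=g^*\omega$ and $H'=g^*H$.
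\end{theorem}

\begin{theorem}\label{thm:slope}
Let $(\cX,\cA)$ be a smooth relatively K\"ahler test configuration for $(X,\alpha)$ dominating $X\times\PP^1$. Let $\cE$ be a $\mathbb C^*$-equivariant vector bundle on $\cX$ which equals $\operatorname{pr}_1^*E$ off the central fiber. If \eqref{KYM} has a solution, then
\[
\DF(\cX,\cA)+\frac{an}{V}\,\delta(\cE,\cA)\cdot\cA^{n-1}-\frac{Q}{(n+1)V}\,\cA^{n+1}\geq0 .
\]
Here $\delta(\cE,\cA)$ is given by the formula in \eqref{charge}, with the same $\kappa$.
\end{theorem}

The earlier existence results for \eqref{KYM} known to us are of two kinds. Some perturb a cscK metric or another known solution \cite{AGG,GT}. Others use a symmetry to reduce the dimension, as on ruled manifolds \cite{KT} or for gravitating vortices (see \cite{AGGPY}). In \cite{AGG}, uniqueness and the lower bound of the K-energy are derived under the assumption that smooth geodesics of a coupled space of metrics exist. For gravitating vortices on a Riemann surface, this assumption was avoided in \cite{AGGPY} by first solving the gauge equation and then using Chen's approximate geodesics. Our proof of Theorem \ref{thm:unique} follows that idea and ends with the perturbation argument of Bando--Mabuchi \cite{BM} and Berman--Berndtsson \cite{BB}.

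The proof of Theorem \ref{thm:exist} goes as follows. Every K\"ahler metric solves a twisted cscK equation. We produce the twisting term as an average of Yang--Mills densities. For this we construct stable bundles whose curvature concentrates along a given complete intersection of codimension two, with estimates that are uniform in the K\"ahler metric. The tensor product of many such bundles has a density which, after normalization, is bounded and weakly close to a smooth function. This suffices for a fixed point argument in a negative Sobolev space. The building block is the ADHM monad \cite{ADHM,Don84}. Gluing concentrated instantons goes back to Taubes \cite{Tau}; see \cite{Wal} for higher dimensions, \cite{YLi} for monads as approximate Hermitian--Einstein metrics, and \cite{JW} for the form of the equation that we use.

The bundle in Theorem \ref{thm:exist} has very large rank. We do not prove that stability of a fixed triple $(X,L,E)$ implies that \eqref{KYM} is solvable.

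\paragraph{Organization of the paper} Section \ref{sec:2} collects the facts on geodesics, test configurations and stable bundles that we need. In section \ref{sec:3} we study the K-energy of \eqref{KYM} and prove Theorems \ref{thm:unique} and \ref{thm:slope}. In section \ref{sec:4} we construct the concentrating bundles and prove Theorem \ref{thm:exist} and Corollary \ref{cor:semi}. Section \ref{sec:4} does not depend on section \ref{sec:3}.

\section{Background}\label{sec:2}

We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$ and $\Lambda_\omega\eta=n\,\eta\wedge\omega^{n-1}/\omega^n$. We put $\Delta_\omega=\Lambda_\omega dd^c$ and $|\nabla v|^2=\Lambda_\omega(dv\wedge d^cv)$. The Ricci form represents $c_1(X)$, and $S_\omega=\Lambda_\omega\Ric(\omega)$ has mean value $\bar S$. Throughout, $\gamma=1/2$ is a H\"older exponent.

\subsection{Geodesics and test configurations}

Fix a K\"ahler form $\omega_0\in\alpha$. Let $\cH$ be the set of smooth functions $\varphi$ with $\omega_\varphi:=\omega_0+dd^c\varphi>0$, and put $\mu_\varphi=\omega_\varphi^n/V$. The Monge--Amp\`ere energy $\EE$ and the K-energy $\cM$ vanish at $0$ and satisfy
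\[
d\EE_\varphi(v)=\int_Xv\,\mu_\varphi,\qquad d\cM_\varphi(v)=-\int_Xv\,(S_{\omega_\varphi}-\bar S)\,\mu_\varphi .
\]
Aubin's functional is $J(\varphi)=\int_X\varphi\,\mu_0-\EE(\varphi)\geq0$. Along a smooth path in $\cH$, put $c(\varphi)=\ddot\varphi-|\nabla\dot\varphi|^2$. Then
\begin{equation}\label{second}
\frac{d^2}{dt^2}\EE=\int_Xc(\varphi)\,\mu_\varphi,\qquad \frac{d^2}{dt^2}\cM=\|\mathcal L\dot\varphi\|^2-\int_Xc(\varphi)\,(S_{\omega_\varphi}-\bar S)\,\mu_\varphi ,
\end{equation}
where $\mathcal Lv$ is a fixed nonzero multiple of $\db\nabla^{1,0}v$.

\begin{theorem}[\cite{Chen}, {\cite[Lemma 3.5]{BB}}]\label{thm:geod}
Any $u_0,u_1\in\cH$ are joined by smooth paths $u^\epsilon_t$ in $\cH$ with $c(u^\epsilon)>0$, which converge in $C^1(X\times[0,1])$ to the weak geodesic $u_t$. The weak geodesic is convex in $t$, satisfies $|\dot u_t|\leq\sup|u_1-u_0|$, and depends continuously on its endpoints in the sup norm. Moreover
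\[
\EE(u_1)-\EE(u_0)=\int_X\dot u_0\,\mu_{u_0}=\int_X\dot u_1\,\mu_{u_1},\qquad \cM(u_1)-\cM(u_0)\geq d\cM_{u_0}(\dot u_0).
\]
\end{theorem}

Test configurations $\pi:(\cX,\cA)\to\PP^1$ are compactified, and are smooth, relatively K\"ahler and dominating $X\times\PP^1$, as in \cite{SD,FS1}. We normalize
\[
\DF(\cX,\cA)=\frac1V\Big(K_{\cX/\PP^1}\cdot\cA^n+\frac{\bar S}{n+1}\cA^{n+1}\Big).
\]
Choose an $\mathbb S^1$-invariant form $\Omega\in\cA$ which becomes K\"ahler after adding a form pulled back from $\PP^1$. Off the central fiber, $\Omega=\omega_0+dd^c\Phi$. Put $\varphi_t=\Phi(\cdot,\tau)$ with $t=-\log|\tau|^2$.

\begin{theorem}[\cite{SD,DR}]\label{thm:SD}
As $t\to\infty$, we have $\EE(\varphi_t)/t\to\cA^{n+1}/((n+1)V)$ and
\[
\cM(\varphi_t)/t\to\MNA(\cX,\cA)\leq\DF(\cX,\cA).
\]
The limit $J^{\operatorname{NA}}(\cX,\cA)$ of $(\sup\varphi_t-\EE(\varphi_t))/t$ exists and does not depend on $\omega_0$ or $\Omega$.
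\end{theorem}

The following result is used only for Corollary \ref{cor:semi}.

\begin{theorem}[\cite{CC,Li,Tru}]\label{thm:twisted}
Let $(X,L)$ be K-semistable, let $\chi\in c_1(L)$ be K\"ahler and let $\ell>0$. Then there is a K\"ahler metric $\omega\in c_1(L)$ such that $S_\omega-\ell\Lambda_\omega\chi$ is constant.
\end{theorem}

Indeed, by Li's slope inequality and Trusiani's regularization of the non-Archimedean entropy, K-semistability implies that $\cM$ has nonnegative slope along every finite energy geodesic ray. Under this condition Chen and Cheng solve the twisted equation for all $\ell>0$.

\subsection{Stable bundles}\label{subsec:HE}

Stability means slope stability with respect to $\alpha$. By \cite{Don85,UY}, the first equation of \eqref{KYM} is solvable for a given $\omega\in\alpha$ if and only if $E$ is polystable. The solution, called Hermitian--Einstein, is unique up to automorphisms of $E$. The bundle is stable exactly when the holonomy of the solution is irreducible. For polystable $E$ we define the \textit{density}
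\[
e_E(\omega):=|B|^2,\qquad B=R_H-\kappa\omega\Id .
\]
The norm is normalized as follows. Where $\omega=\sum\sqrt{-1}\,dz_p\wedge d\bar z_p$ and $B=\sum B_{p\bar q}\sqrt{-1}\,dz_p\wedge d\bar z_q$, we put $|B|^2=\sum\tr(B_{p\bar q}B_{p\bar q}^*)$. Since $\Lambda_\omega B=0$,
\begin{equation}\label{CW}
e_E(\omega)\,\omega^n=-n(n-1)\tr(B\wedge B)\wedge\omega^{n-2}.
\end{equation}
So the mean value $\bar e_E$ of the density is topological, and $Q=a\bar e_E$.

If $E$ is stable, the linearized Hermitian--Einstein equation is a multiple of the rough Laplacian on Hermitian endomorphisms, and its kernel consists of the scalars. We can therefore apply the implicit function theorem near a smooth solution. For each $k\geq0$, the normalized solution $H\in C^{k+2,\gamma}$ depends real analytically on the K\"ahler potential in $C^{k+2,\gamma}$, and on the parameters of a holomorphic family of bundles. For a polystable bundle we apply this to each stable summand.

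\begin{theorem}[{\cite[Appendix]{Mar}}]\label{thm:Mar}
On a polarized manifold of dimension $n\geq2$ there is, for every $r\geq n$, a stable vector bundle of rank $r$ with trivial determinant.
\end{theorem}

\section{The K-energy of the K\"ahler--Yang--Mills equations}\label{sec:3}

In this section $E$ is polystable.

\subsection{A Chen--Tian formula and the second variation}

It is convenient to put $B_H:=R_H-\kappa\omega_0\Id$, with the fixed form $\omega_0$. Then $\Lambda_{\omega_\varphi}B_H=0$ if and only if $He^{-\kappa\varphi}$ is Hermitian--Einstein for $\omega_\varphi$. In this section the pair $(\varphi,H)$ stands for $(\omega_\varphi,He^{-\kappa\varphi})$.

Fix a metric $H_0$. For $H=H_0e^u$ consider the Bott--Chern form
\[
\operatorname{bc}(H)=-2\int_0^1\tr(u\,B_{H_0e^{tu}})\,dt .
\]
It satisfies $dd^c\operatorname{bc}(H)=\tr B_H^2-\tr B_{H_0}^2$, and its variation is $-2\tr(H^{-1}\dot HB_H)$ modulo the images of $\partial$ and $\db$ \cite{Don85}.

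\begin{definition}\label{def:K}
The K-energy of \eqref{KYM} is $\cM_a(\varphi,H):=\cM(\varphi)+a\big(\cD(\varphi,H)-\bar e_E\EE(\varphi)\big)$, where
\begin{equation}\label{D}
\cD(\varphi,H):=-\frac nV\int_X\Big(\operatorname{bc}(H)\wedge\omega_\varphi^{n-1}+\varphi\,\tr B_{H_0}^2\wedge\sum_{q=0}^{n-2}\omega_\varphi^q\wedge\omega_0^{n-2-q}\Big).
\end{equation}
\end{definition}

Integration by parts gives
\begin{equation}\label{dD}
d\cD(\dot\varphi,\dot H)=-\frac{n(n-1)}V\int_X\dot\varphi\,\tr B_H^2\wedge\omega_\varphi^{n-2}+\frac{2n}V\int_X\tr(H^{-1}\dot HB_H)\wedge\omega_\varphi^{n-1}.
\end{equation}
So the critical points of $\cM_a$ are the solutions of \eqref{KYM}. Up to normalization, $\cM_a$ is the K-energy of \cite{AGG}.

For fixed $\varphi$, the functional $\cD(\varphi,\cdot)$ is a positive multiple of Donaldson's functional, up to an additive constant. Its minima are the metrics with $\Lambda_{\omega_\varphi}B_H=0$. We write $\cD(\varphi)$ and $\cM_a(\varphi)$ for the minimal values in $H$. By \eqref{CW} and \eqref{dD},
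\begin{equation}\label{dDred}
d\cD_\varphi(v)=\int_Xv\,e_E(\omega_\varphi)\,\mu_\varphi .
\end{equation}

\begin{lemma}\label{lem:ddc}
Let $(\varphi_\tau,H_\tau)$ be a smooth family over a Riemann surface $\Sigma$. Regard it as a function $\Phi$ on $X\times\Sigma$ and a metric $\mathbf H$ on $\operatorname{pr}_1^*E$. Put $\Omega=\omega_0+dd^c\Phi$ and $\mathbf B=R_{\mathbf H}-\kappa\omega_0\Id$. Then
\[
dd^c_\tau\,\cD(\varphi_\tau,H_\tau)=-\frac nV\int_X\tr\mathbf B^2\wedge\Omega^{n-1}.
\]
\end{lemma}

\begin{proof}
The integrand of \eqref{D} is the restriction to the fibers of the form on $X\times\Sigma$ given by the same expression in $\mathbf H$, $\Phi$ and $\Omega$. The $dd^c$ of that form is
\[
(\tr\mathbf B^2-\tr B_{H_0}^2)\wedge\Omega^{n-1}+\tr B_{H_0}^2\wedge(\Omega^{n-1}-\omega_0^{n-1}).
\]
The form $\tr B_{H_0}^2\wedge\omega_0^{n-1}$ vanishes for degree reasons, and fiber integration commutes with $dd^c$.
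\end{proof}

The next computation is the one behind the positivity of the Weil--Petersson form on moduli of stable bundles (cf.\ \cite{ST}), with a varying K\"ahler metric.

\begin{proposition}\label{prop:second}
Along any smooth path $\varphi_t$ in $\cH$,
\begin{equation}\label{secondD}
\frac{d^2}{dt^2}\cD(\varphi_t)=\int_X\big(c(\varphi)\,e_E(\omega_\varphi)+2|\beta|^2\big)\,\mu_\varphi
\end{equation}
for an $\operatorname{End}E$-valued $(0,1)$-form $\beta$. If at some time $\beta=0$ and $\xi=\nabla^{1,0}\dot\varphi$ is holomorphic, then $\xi$ lifts to $E$.
\end{proposition}

\begin{proof}
Choose $H_t$ smoothly with $\Lambda_{\omega_{\varphi_t}}B_{H_t}=0$, and apply Lemma \ref{lem:ddc} with $t=\operatorname{Re}\tau$. At a given point choose linear coordinates $z_0,\dots,z_n$ with the following properties, where $\theta_p=\sqrt{-1}\,dz_p\wedge d\bar z_p$. The coordinate $z_0$ is a multiple of $\tau$, we have $\theta_0=dt\wedge d^ct$, and
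\[
\Omega=c(\varphi)\,\theta_0+\theta_1+\dots+\theta_n .
\]
Write $\mathbf B=\sum B_{p\bar q}\sqrt{-1}\,dz_p\wedge d\bar z_q$, so that $B_{p\bar q}^*=B_{q\bar p}$. Then $n\tr\mathbf B^2\wedge\Omega^{n-1}$ is $\omega_\varphi^n\wedge\theta_0$ times
\[
c(\varphi)\sum_{p,q\geq1}\tr\big(B_{p\bar p}B_{q\bar q}-B_{p\bar q}B_{q\bar p}\big)+2\sum_{q\geq1}\tr\big(B_{0\bar0}B_{q\bar q}-B_{0\bar q}B_{q\bar0}\big).
\]
Since $\sum_{q\geq1}B_{q\bar q}=0$, this equals $-c(\varphi)e_E-2|\beta|^2$ with $\beta=\sum_{q\geq1}B_{0\bar q}\,d\bar z_q$. This proves \eqref{secondD}.

Up to a constant, $\beta$ is the contraction of $\mathbf B$ with the horizontal lift of $\partial_\tau$, restricted to the fiber. This lift is $\partial_\tau$ plus a nonzero multiple of $\xi$. The contraction with $\partial_\tau$ is a multiple of $\db(H^{-1}\dot H)$. So if $\beta=0$, then $\iota_\xi B_H$ is $\db$-exact. If $\xi$ is also holomorphic, then $\iota_\xi\omega_0=\iota_\xi\omega_\varphi-\iota_\xi dd^c\varphi$ is $\db$-exact, and hence so is $\iota_\xi F_H$. The class of $\iota_\xi F_H$ in $H^1(X,\operatorname{End}E)$ is the obstruction to lifting $\xi$ \cite{At}.
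\end{proof}

\begin{corollary}\label{cor:subslope}
If $u_t$ is the weak geodesic joining $u_0,u_1\in\cH$, then
\[
d\cM_{a,u_0}(\dot u_0)\leq\cM_a(u_1)-\cM_a(u_0)\leq d\cM_{a,u_1}(\dot u_1).
\]
\end{corollary}

\begin{proof}
By \eqref{secondD}, $\cD$ is convex along the paths $u^\epsilon_t$ of Theorem \ref{thm:geod}. So $\cD(u_1)-\cD(u_0)\geq d\cD_{u_0}(\dot u_0^\epsilon)$. Let $\epsilon\to0$, using \eqref{dDred}, and add the statements on $\cM$ and $\EE$ in Theorem \ref{thm:geod}. This is the first inequality. Reversing the geodesic gives the second.
\end{proof}

\subsection{Uniqueness}

Let $\Gamma=\{g\in\Aut_0(X):g^*E\simeq E\}$. This group maps solutions of \eqref{KYM} to solutions.

\begin{lemma}\label{lem:orbit}
For any K\"ahler form $\omega\in\alpha$, the function $g\mapsto J(g^*\omega)$ attains its minimum on $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $g^*\omega=\omega_\varphi$ and $J(\varphi)\leq C$. We have $\Delta_{\omega_0}\varphi>-n$ and $\Delta_{g^*\omega}\varphi<n$. Since $g^*\omega$ is isometric to $\omega$, the Green functions of both metrics are uniformly bounded below. Hence
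\[
\operatorname{osc}\varphi\leq\int_X\varphi\,(\mu_0-\mu_\varphi)+C\leq(n+1)J(\varphi)+C\leq C'.
\]
The Ricci curvature of $g^*\omega$ is uniformly bounded. So the Chern--Lu inequality and the maximum principle for $\log\Lambda_{g^*\omega}\omega_0-C''\varphi$ give $\omega_0\leq Cg^*\omega$. The potential of $(g^{-1})^*\omega$ also has bounded oscillation, so the same bound holds for $g^{-1}$. Thus $g$ and $g^{-1}$ are uniformly Lipschitz, and a minimizing sequence has a limit $g\in\Aut_0(X)$.

For each stable summand $E'$ of $E$, semicontinuity gives
\[
\dim\operatorname{Hom}(E',g^*E)\geq\dim\operatorname{Hom}(E',E).
\]
Since $g^*E$ is polystable of the same rank and slope as $E$, it follows that $g^*E\simeq E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
A solution is a critical point $u_0$ of $\cM_a(\varphi)$. Corollary \ref{cor:subslope} gives $\cM_a(u_1,H)\geq\cM_a(u_1)\geq\cM_a(u_0)$ for all $(u_1,H)$. This proves (i).

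For (ii), let $u_0,u_1$ be solutions. By Lemma \ref{lem:orbit} we may assume that each of them minimizes $J$ on its $\Gamma$-orbit. Let $\mathbb L_i$ be minus the linearization of $S_{\omega_\varphi}-ae_E(\omega_\varphi)$ at $u_i$. It is the Hessian of $\cM_a$ at a critical point, so it is symmetric with respect to $\mu_{u_i}$. By \eqref{second} and \eqref{secondD},
\[
\int_Xv\,\mathbb L_iv\,\mu_{u_i}=\|\mathcal Lv\|^2+2a\|\beta\|^2 .
\]
By section \ref{subsec:HE}, $\mathbb L_i$ is an elliptic operator of order four plus an operator that is bounded from $C^{k+2,\gamma}$ to $C^{k,\gamma}$ for all $k$. It is therefore Fredholm of index zero, and its image is the orthogonal complement of its kernel.

If $\mathbb L_iv=0$, then $\xi=\nabla^{1,0}v$ is holomorphic and lifts to $E$, by Proposition \ref{prop:second}. The flow of $\operatorname{Re}\xi$ lies in $\Gamma$ and moves $\omega_{u_i}$ in the direction of $dd^cv$. Hence
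\[
0=dJ_{u_i}(v)=\int_Xv\,(\mu_0-\mu_{u_i}).
\]
So there are smooth functions $v_i$ with $(\mathbb L_iv_i)\,\mu_{u_i}=\mu_{u_i}-\mu_0$. At the points $u_i^s=u_i+sv_i$, the differential of $\cM_a+sJ$ is then given by a density of size $O(s^2)$.

Let $u^s_t$ be the weak geodesic joining $u^s_0$ and $u^s_1$, for small $s>0$. Its velocity is uniformly bounded. By Theorem \ref{thm:geod} and Corollary \ref{cor:subslope},
\[
s\int_X(\dot u_1^s-\dot u_0^s)\,\mu_0\leq d(\cM_a+sJ)_{u_1^s}(\dot u_1^s)-d(\cM_a+sJ)_{u_0^s}(\dot u_0^s)=O(s^2).
\]
By convexity in $t$ we have $0\leq(1-t)u_0^s+tu_1^s-u_t^s\leq\dot u_1^s-\dot u_0^s$. Letting $s\to0$, we find that the weak geodesic from $u_0$ to $u_1$ is the linear path. A linear path is a subgeodesic only if $\nabla(u_1-u_0)=0$. Hence $\omega_{u_0}=\omega_{u_1}$. The Hermitian--Einstein metrics then agree up to an automorphism of $E$.
\end{proof}

\subsection{Slope formula}

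Let $(\cX,\cA,\cE)$ be as in Theorem \ref{thm:slope}, and let $\Omega$, $\Phi$, $\varphi_t$ be as in Theorem \ref{thm:SD}. Choose a smooth $\mathbb S^1$-invariant metric $\tilde H$ on $\cE$. Off the central fiber put $\mathbf H=\tilde He^{\kappa\Phi}$, and let $H_t$ be its restriction to the fiber over $\tau$.

\begin{proposition}\label{prop:slope}
We have
\[
\lim_{t\to\infty}\frac{\cM_a(\varphi_t,H_t)}t=\MNA(\cX,\cA)+\frac{an}{V}\,\delta(\cE,\cA)\cdot\cA^{n-1}-\frac{Q}{(n+1)V}\,\cA^{n+1}.
\]
\end{proposition}

\begin{proof}
The form $\mathbf B=R_{\mathbf H}-\kappa\omega_0\Id=R_{\tilde H}-\kappa\Omega\Id$ is smooth on $\cX$, and $-\tr\mathbf B^2$ represents $\delta(\cE,\cA)$. The function $f=\cD(\varphi_t,H_t)$ is smooth and $\mathbb S^1$-invariant on $\PP^1\setminus\{0\}$. By Stokes' theorem and Lemma \ref{lem:ddc},
\[
\frac{df}{dt}=\int_{|\tau|^2>e^{-t}}dd^cf\longrightarrow-\frac nV\int_{\cX}\tr\mathbf B^2\wedge\Omega^{n-1}=\frac nV\,\delta(\cE,\cA)\cdot\cA^{n-1}.
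\]
The other terms are given by Theorem \ref{thm:SD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
By Theorem \ref{thm:unique} (i), $\cM_a$ is bounded below, so the limit in Proposition \ref{prop:slope} is nonnegative. It remains to use $\MNA\leq\DF$.
\end{proof}

\section{Existence on polarized manifolds}\label{sec:4}

From now on $\alpha=c_1(L)$. Fix a prime $r\geq n+2$ and, by Theorem \ref{thm:Mar}, a stable bundle $G$ of rank $r$ with trivial determinant. Primality is used only in Lemma \ref{lem:tensor}. All bundles to which we apply \eqref{KYM} in this section have $\kappa=0$.

\subsection{Bundles concentrating in codimension two}

A general section of a globally generated bundle of rank greater than $n$ vanishes nowhere. So we can fix a negative power $A$ of $L$ and a nowhere vanishing map $j:A\to G$. For $k$ large put
\[
W=L^k\oplus L^k,\qquad A'=A\otimes\det W .
\]
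The bundle $(G/jA)^*\otimes A'$ is globally generated of rank $r-1>n$. Hence there is a nowhere vanishing map $i:G\to A'$ with $i\circ j=0$.

Let $\cT\subset H^0(X,W)$ be the set of sections transverse to the zero section. It is Zariski open and nonempty. For $s\in\cT$, the zero set $Z_s$ is smooth of codimension two, and it is connected if $n\geq3$. For $\lambda>0$ consider the monad
\begin{equation}\label{monad}
A\xrightarrow{\ f_1\ }(A\otimes W)\oplus G\xrightarrow{\ f_2\ }A',\qquad f_1=(s,\lambda j),\qquad f_2(w,g)=s\wedge w+\lambda\,i(g).
\end{equation}
We have $f_2f_1=0$, and $f_1,f_2$ vanish nowhere. So $E_{s,\lambda}:=\ker f_2/\operatorname{im}f_1$ is a vector bundle of rank $r$. Additivity of the determinant and of the Chern character gives
\begin{equation}\label{chern}
\det E_{s,\lambda}\simeq\mathcal O_X,\qquad \ch_2(E_{s,\lambda})=\ch_2(G)-k^2\alpha^2=\ch_2(G)-[Z_s].
\end{equation}
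On $X\setminus Z_s$ the complex \eqref{monad} is still a monad when $\lambda=0$, with cohomology $G$. Thus $E_{s,\lambda}\to G$ on compact subsets of $X\setminus Z_s$ as $\lambda\to0$.

In this subsection and the next one we fix $k$, a compact set $K\subset\cT$ and a smooth K\"ahler metric $\omega_1\in\alpha$. For small $\epsilon>0$ let
\[
\cU=\{\omega_1+dd^c\varphi:\|\varphi\|_{C^{2,\gamma}}\leq\epsilon\}.
\]
For $\omega\in\cU$, let $H_G(\omega)$ be the normalized Hermitian--Einstein metric on $G$. By section \ref{subsec:HE} it exists, depends continuously on $\omega$, and is uniformly bounded in $C^{2,\gamma}$. The metrics in $\cU$ are only $C^\gamma$. They are closed as currents, so the usual integrations by parts remain valid.

\begin{proposition}\label{prop:glue}
There are $\epsilon,\lambda_0,C>0$ such that the following holds for $s\in K$, $0<\lambda\leq\lambda_0$ and $\omega\in\cU$.\\
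$(\mathrm i)$ $E_{s,\lambda}$ is stable and has a $C^{2,\gamma}$ metric $H$ with $\Lambda_\omega R_H=0$. The density $e_{s,\lambda}(\omega)=|R_H|^2\in C^0(X)$ depends continuously on $\omega\in\cU$.\\
$(\mathrm{ii})$ $e_{s,\lambda}(\omega)\leq C\big(1+\lambda\,(|s|^2+\lambda^2)^{-5/2}\big)$.\\
$(\mathrm{iii})$ For every continuous function $f$, uniformly in $s\in K$ and $\omega\in\cU$,
\[
\lim_{\lambda\to0}\int_Xf\,e_{s,\lambda}(\omega)\,\omega^n=\int_Xf\,e_G(\omega)\,\omega^n+2n(n-1)\int_{Z_s}f\,\omega^{n-2}.
\]
\end{proposition}

Until the end of its proof, constants are independent of $s\in K$, of $\omega\in\cU$, and of $\epsilon$ and $\lambda$ once these are small. We first construct an approximate solution.

Fix a metric $|\cdot|_0$ on $W$ with Chern connection $\nabla^0$. Give $W$ the new metric whose dual is
\[
|\eta|^2=|\eta\circ\nabla^0s|^2_{\omega_1}+|s|_0^2\,|\eta|_0^2,\qquad\eta\in W^*.
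\]
It is positive by transversality and depends smoothly on $s$. Along $Z_s$ it makes the derivative of $s$ an isometry from the normal bundle onto $W$. Taking the adjoint with respect to $\omega\in\cU$, we get
\begin{equation}\label{coiso}
(\nabla s)(\nabla s)^*=\Id_W+O(\epsilon+|s|).
\end{equation}
Give $G$ the metric $H_G(\omega)$, and give $A'=A\otimes\det W$ the product metric. There is a unique metric on $A$ for which $|i|=|j|$ on $X$. Then
\[
|f_1|^2=|f_2|^2=|s|^2+\lambda^2|j|^2,
\]
which is comparable to $\rho^2$, where $\rho:=(|s|^2+\lambda^2)^{1/2}$. Let $H_0$ be the metric on $E_{s,\lambda}$ obtained by identifying it with $\ker f_2\cap(\operatorname{im}f_1)^\perp$.

For $x\in X$ let $B_x$ be a coordinate ball of radius $\delta_0\rho(x)$, rescaled to unit size. Here $\delta_0>0$ is small and fixed. On $B_x$ the function $\rho$ is comparable to $\rho(x)$. The holomorphic maps $f_1/\rho(x)$ and $f_2/\rho(x)$ are bounded with all derivatives, and their norms are bounded below. So $E_{s,\lambda}$ has a holomorphic frame on $B_x$ in which $H_0$ and $H_0^{-1}$ are uniformly bounded in $C^{2,\gamma}$. For endomorphisms of $E_{s,\lambda}$ we use these frames and the rescaled coordinates to define
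\[
\|u\|_2=\sup_x\Big(\frac{\rho(x)}\lambda\Big)^{1/2}\|u\|_{C^{2,\gamma}(B_x)},\qquad
\|f\|_0=\sup_x\,\rho(x)^2\Big(\frac{\rho(x)}\lambda\Big)^{1/2}\|f\|_{C^{\gamma}(B_x)}.
\]

\begin{lemma}\label{lem:approx}
We have $|R_{H_0}|\leq C(1+\lambda^2\rho^{-4})$ and $\|\Lambda_\omega R_{H_0}\|_0\leq C(\epsilon+\lambda)$.
\end{lemma}

\begin{proof}
Let $y=(w,g)\in\ker f_2\cap(\operatorname{im}f_1)^\perp$ be a unit vector, and let $\xi$ be a tangent vector of type $(1,0)$. The curvature formulas for a subbundle and for a quotient give
\begin{equation}\label{curv}
\begin{aligned}
\langle F_{H_0}(\xi,\bar\xi)y,y\rangle={}&\langle F_{A\otimes W}(\xi,\bar\xi)w,w\rangle+\langle F_G(\xi,\bar\xi)g,g\rangle\\
&+\frac{|\langle\nabla_\xi s,w\rangle+\lambda\langle\nabla_\xi j,g\rangle|^2-|\nabla_\xi s\wedge w+\lambda(\nabla_\xi i)g|^2}{|s|^2+\lambda^2|j|^2}.
\end{aligned}
\end{equation}
The conditions on $y$ read
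\begin{equation}\label{w}
\langle w,s\rangle=-\lambda\langle g,j\rangle,\qquad s\wedge w=-\lambda\,i(g).
\end{equation}
Since $|s|^2|w|^2=|\langle w,s\rangle|^2+|s\wedge w|^2$ and $|w|\leq1$, they imply $|w|\leq C\lambda/\rho$. This gives the first estimate.

Now sum \eqref{curv} over an $\omega$-orthonormal basis $\xi_p$. The term with $F_G$ disappears. The term with $F_{A\otimes W}$ is $O(\lambda^2\rho^{-2})$. Since $W$ has rank two, \eqref{coiso} shows that both
\[
\sum_p|\langle\nabla_{\xi_p}s,w\rangle|^2\qquad\text{and}\qquad\sum_p|\nabla_{\xi_p}s\wedge w|^2
\]
equal $|w|^2(1+O(\epsilon+\rho))$. So their leading parts cancel. The remaining terms of the numerator are $O(\lambda|w|+\lambda^2)=O(\lambda^2/\rho)$. Altogether
\[
|\Lambda_\omega R_{H_0}|\leq C(\epsilon+\rho)\,\lambda^2\rho^{-4}.
\]

The same bound holds in $C^\gamma(B_x)$, because it holds there for each factor. This is clear for the error in \eqref{coiso}. For the map $y\mapsto w$, solve the linear equations \eqref{w} for $w$ if $|s(x)|\geq\lambda$, and note that $\lambda/\rho$ is comparable to $1$ otherwise. Finally $(\epsilon+\rho)(\lambda/\rho)^{3/2}\leq\epsilon+\lambda$.
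\end{proof}

\subsection{Hermitian--Einstein metrics on the concentrating bundles}

For an $H_0$-Hermitian endomorphism $u$ put $\mathcal G(u)=e^{u/2}(\Lambda_\omega R_{H_0e^u})e^{-u/2}$. This endomorphism is again $H_0$-Hermitian, and $\int_X\tr\mathcal G(u)\,\omega^n=0$ by \eqref{chern}. The derivative of $\mathcal G$ at $0$ is
\[
\cP u=\frac{\sqrt{-1}}{4\pi}\Lambda_\omega(\db\partial_{H_0}-\partial_{H_0}\db)u,
\]
a positive multiple of the rough Laplacian $\nabla^*\nabla u$.

\begin{lemma}\label{lem:linear}
For $\epsilon$ and $\lambda$ small, every Hermitian $u$ with $\int_X\tr u\,\omega^n=0$ satisfies $\|u\|_2\leq C\|\cP u\|_0$.
\end{lemma}

\begin{proof}
We first prove the uniform Poincar\'e inequality
\begin{equation}\label{poincare}
\|u\|_{L^2}\leq C\|\nabla u\|_{L^2}.
\end{equation}
If it fails, there are $\lambda_m\to0$, $s_m\to s$, $\omega_m\to\omega$ in $C^0$, and $u_m$ with $\|u_m\|_{L^2}=1$ and $\|\nabla u_m\|_{L^2}\to0$. By Kato's inequality and the scalar Poincar\'e inequality, $|u_m|$ tends to a nonzero constant in $L^2(X)$. In particular no mass is lost near $Z_s$. On $X\setminus Z_s$ a subsequence of $u_m$ converges in $L^2_{\rm loc}$ to a nonzero holomorphic endomorphism $u$ of $G$ with $\int_X\tr u\,\omega^n=0$. It extends across $Z_s$ by Hartogs' theorem. This is impossible, since a stable bundle has only scalar endomorphisms.

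Next we construct a barrier. By \eqref{coiso},
\[
\sum_p\partial_p\partial_{\bar p}\,\rho^2=2+O(\epsilon+|s|),\qquad\sum_p|\partial_p\rho^2|^2=|s|^2\big(1+O(\epsilon+|s|)\big)
\]
in $\omega$-orthonormal coordinates at a point. Therefore
\[
\sum_p\partial_p\partial_{\bar p}\,\rho^{-1/2}\leq\rho^{-5/2}\Big(-\frac12+\frac5{16}+O(\epsilon+|s|)\Big).
\]
For $\epsilon$ small it follows that $\Delta_\omega\rho^{-1/2}\leq-c\,\rho^{-5/2}+C$ on $X$, with $c>0$.

Now suppose that $\|\cP u\|_0=1$. Kato's inequality gives $\Delta_\omega|u|\geq-C\lambda^{1/2}\rho^{-5/2}$ weakly. So for a suitable $C_1$,
\[
\Delta_\omega\big(|u|-C_1\lambda^{1/2}\rho^{-1/2}\big)\geq-C\lambda^{1/2}.
\]
The mean value inequality for subsolutions and the bound $\rho\leq C$ yield
\begin{equation}\label{sup}
|u|\leq C\lambda^{1/2}\rho^{-1/2}+C\|u\|_{L^2}.
\end{equation}
Since $Z_s$ has real codimension four, $\int_X\rho^{-3}\omega^n\leq C$. By \eqref{poincare} and \eqref{sup},
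\[
\|u\|_{L^2}^2\leq C\int_X|u|\,|\cP u|\,\omega^n\leq C\lambda+C\lambda^{1/2}\|u\|_{L^2}.
\]
Hence $\|u\|_{L^2}\leq C\lambda^{1/2}$, and \eqref{sup} becomes $|u|\leq C(\lambda/\rho)^{1/2}$. The interior Schauder estimates on the balls $B_x$ complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
(i) The operator $\cP$ has index zero. By Lemma \ref{lem:linear} it is an isomorphism, with uniformly bounded inverse, between the spaces of Hermitian endomorphisms whose trace has integral zero. Write
\[
\mathcal G(u)=\Lambda_\omega R_{H_0}+\cP u+\mathcal Q(u).
\]
On each $B_x$, the term $\rho(x)^2\mathcal Q(u)$ is at least quadratic in $u$ and its first two rescaled derivatives, with coefficients bounded in $C^\gamma$. As $\lambda\leq\rho$, for $\|u\|_2,\|v\|_2\leq1$ we get
\[
\|\mathcal Q(u)-\mathcal Q(v)\|_0\leq C(\|u\|_2+\|v\|_2)\|u-v\|_2 .
\]
Choose $\epsilon$ and $\lambda_0$ small. By Lemma \ref{lem:approx} and the contraction principle, $\mathcal G(u)=0$ has a solution with
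\begin{equation}\label{usmall}
\|u\|_2\leq C(\epsilon+\lambda).
\end{equation}
It is unique in a ball of fixed radius and depends continuously on $\omega$. Put $H=H_0e^u$.

For $\omega=\omega_1$ the metric $H$ is smooth, so $E_{s,\lambda}$ is polystable. If it were not stable, rescaling $H$ on one summand would give further normalized solutions near $u$. This contradicts uniqueness.

(ii) By \eqref{usmall} and Lemma \ref{lem:approx}, $|R_H|\leq C(1+\lambda^{1/2}\rho^{-5/2})$.

(iii) By compactness it suffices to consider sequences $\lambda_m\to0$, $s_m\to s$ and $\omega_m\to\omega$ in $C^0$, along which $H_G(\omega_m)$ converges in $C^2$. Let $H_m$ be the corresponding solutions and put
\[
T_m=\tr R_{H_G(\omega_m)}^2-\tr R_{H_m}^2 .
\]
These are closed real $(2,2)$-forms, in the class $2[Z_s]$ by \eqref{chern}. By (ii) they are bounded in $L^1$. By \eqref{usmall}, $H_m$ and $H_G(\omega_m)$ have the same $C^2$ limit on compact subsets of $X\setminus Z_s$, so $T_m\to0$ there. Any weak limit $T$ is thus a closed $(2,2)$-current of order zero supported on $Z_s$. By the support theorem \cite[III.2.14]{Dem}, $T$ is a linear combination of the components of $Z_s$.

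If $n\geq3$, then $Z_s$ is connected, and the cohomology class forces $T=2[Z_s]$. Let $n=2$. Near any point of $Z_s$ there are holomorphic coordinates and frames in which $s=(z_1,z_2)$, the map $j$ is the first basis vector of $G$, and $i$ is the second dual basis vector. So the monads \eqref{monad} have the same germ at all points of the zero set. The multiplicity of $T$ at such a point is $\lim\int_UT_m$, for a small ball $U$ around it. This limit does not change if we replace the metrics on $E_{s_m,\lambda_m}$ and $G$ by those induced by the standard metrics of the frames. Indeed, by Stokes' theorem the change is the integral over $\partial U$ of the difference of two Chern--Simons forms, and these forms have the same limit. Hence all multiplicities are equal, and again $T=2[Z_s]$.

Finally, \eqref{CW} gives $(e_{s_m,\lambda_m}-e_G)\,\omega_m^n=n(n-1)\,T_m\wedge\omega_m^{n-2}$, and (iii) follows.
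\end{proof}

The next lemma lets us add densities while keeping the bundle stable.

\begin{lemma}\label{lem:tensor}
Let $K$ be the closure of a connected open set $K^\circ$, and let $\lambda$ be small. For every $N$, the bundle $E=\bigotimes_{l=1}^NE_{s_l,\lambda}$ is stable for a dense set of $(s_1,\dots,s_N)\in(K^\circ)^N$. Its density is $e_E=r^{N-1}\sum_le_{s_l,\lambda}$.
\end{lemma}

\begin{proof}
The tensor product of the Hermitian--Einstein metrics is Hermitian--Einstein. The curvature of each factor is trace free, because its trace is $dd^c$-exact and primitive. This gives the formula for $e_E$.

For stability we use the metric $\omega_1$, for which all estimates above hold with $\epsilon=0$. Let $\mathfrak h_s\subset\mathfrak{su}(r)$ be the holonomy algebra of $E_{s,\lambda}$. At a point of $Z_s$, the fiber of $E_{s,\lambda}$ contains $A\otimes W$ as an orthogonal summand. Let $\xi$ be a unit normal vector there, and let $\Pi_\xi$ be the orthogonal projection onto the line spanned by $\nabla_\xi s$. By \eqref{curv} and \eqref{usmall},
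\[
\lambda^2|j|^2\,F_H(\xi,\bar\xi)=\big((2\Pi_\xi-\Id_{A\otimes W})\oplus0\big)+O(\lambda).
\]
These endomorphisms do not commute for two directions which make an angle $\pi/4$. So $\mathfrak h_s$ is not abelian when $\lambda$ is small.

The holonomy group acts irreducibly on $\mathbb C^r$ and normalizes $\mathfrak h_s$. So all irreducible $\mathfrak h_s$-summands of $\mathbb C^r$ have the same dimension. Since $r$ is prime and $\mathfrak h_s$ is not abelian, $\mathfrak h_s$ acts irreducibly. It is therefore semisimple. It is even simple, since otherwise $\mathbb C^r$ would be a nontrivial tensor product.

The holonomy algebra of $E$ is a subalgebra of $\bigoplus_l\mathfrak h_{s_l}$ which maps onto each summand. By Goursat's lemma, either it is the whole sum, or its image in some $\mathfrak h_{s_l}\oplus\mathfrak h_{s_m}$ is the graph of an isomorphism. In the first case it acts irreducibly, and $E$ is stable. In the second case the isomorphism matches the two curvature forms, after parallel transport to the base point. Invariant inner products on a simple algebra are proportional, so $e_{s_l,\lambda}(\omega_1)$ and $e_{s_m,\lambda}(\omega_1)$ are proportional. They have the same nonzero integral, so they are equal.

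Thus $E$ is stable as soon as the $N$ densities are pairwise distinct. The map $s\mapsto e_{s,\lambda}(\omega_1)$ is real analytic on $K^\circ$, by section \ref{subsec:HE}. For small $\lambda$ it is not constant, by Proposition \ref{prop:glue} (iii). Its level sets are therefore nowhere dense, which proves the lemma.
\end{proof}

\subsection{The limit equation}

Let $\omega,\chi\in c_1(L)$ be K\"ahler forms and let $\ell>0$. Suppose that
\begin{equation}\label{tw}
S_\omega-\ell\,\Lambda_\omega\chi=c_0
\end{equation}
for a constant $c_0$. We now take $\omega$ as the reference form, so that $\omega_\varphi=\omega+dd^c\varphi$.

Fix $p>4n$. Let $\mathcal W^3$ be the space of $W^{3,p}$ functions of mean zero. It embeds compactly in $C^{2,\gamma}$. Let $\mathcal W^{-1}$ be the space of top degree forms of class $W^{-1,p}$ with integral zero. The function $F_\varphi=\log(\omega_\varphi^n/\omega^n)$ lies in the Banach algebra $W^{1,p}$, and
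\[
S_{\omega_\varphi}\,\omega_\varphi^n=n\Ric(\omega)\wedge\omega_\varphi^{n-1}-n\,d\big(d^cF_\varphi\wedge\omega_\varphi^{n-1}\big).
\]
So $\varphi\mapsto S_{\omega_\varphi}\omega_\varphi^n$ is a smooth map from a neighborhood of $0$ in $\mathcal W^3$ to $W^{-1,p}$.

\begin{lemma}\label{lem:reg}
Suppose that $\varphi\in\mathcal W^3$, with $\omega_\varphi>0$, satisfies
\[
S_{\omega_\varphi}\omega_\varphi^n=\Big(c+\sum_lb_l|R_{H_l}|^2\Big)\omega_\varphi^n+\Theta\wedge\omega_\varphi^{n-2}.
\]
Here $c$ and $b_l$ are constants, $\Theta$ is a smooth form, and the $H_l$ are finitely many $C^{2,\gamma}$ metrics with $\Lambda_{\omega_\varphi}R_{H_l}=0$. Then $\varphi$ and the $H_l$ are smooth.
\end{lemma}

\begin{proof}
The function $F_\varphi$ is a weak solution of $\Delta_{\omega_\varphi}F_\varphi=f$ with $f\in C^\gamma$. Schauder theory and the uniqueness of weak solutions up to constants give $F_\varphi\in C^{2,\gamma}$. The Monge--Amp\`ere equation then gives $\varphi\in C^{4,\gamma}$, and the Hermitian--Einstein equation gives $H_l\in C^{4,\gamma}$. Now iterate.
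\end{proof}

Let $\nu$ be a smooth probability measure with compact support in $\cT$. The averaged current
\[
\Theta=\int[Z_s]\,d\nu(s)
\]
is a smooth closed form in the class $k^2\alpha^2$. Indeed, it is the push-forward of a smooth compactly supported form under the submersion $\{(x,s):s(x)=0\}\to X$. Put $b=\ell/(2(n-1)k^2)$ and
\[
\cF_1(\varphi)=\big(S_{\omega_\varphi}-c_1-b\,e_G(\omega_\varphi)\big)\,\omega_\varphi^n-2n(n-1)\,b\,\Theta\wedge\omega_\varphi^{n-2}.
\]
The constant $c_1=c_0-b\bar e_G$ is chosen so that $\cF_1$ takes values in $\mathcal W^{-1}$.

\begin{proposition}\label{prop:limit}
For every $\varepsilon>0$ there are $k$ and $\nu$ such that $b\bar e_G<\varepsilon$ and $\cF_1$ has a smooth zero $\varphi_1$ with $\|\varphi_1\|_{W^{3,p}}<\varepsilon$. Moreover, the derivative of $\cF_1:\mathcal W^3\to\mathcal W^{-1}$ at $\varphi_1$ is invertible.
\end{proposition}

\begin{proof}
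Consider first
\[
\cF_0(\varphi)=(S_{\omega_\varphi}-c_0)\,\omega_\varphi^n-n\ell\,\chi\wedge\omega\wedge\omega_\varphi^{n-2}.
\]
By \eqref{tw}, $\cF_0(0)=0$. The derivative $D\cF_0$ at $0$ is an elliptic operator of order four and index zero. Apply \eqref{second} to the path $tv$ and use \eqref{tw}. With $\mu=\omega^n/V$ we get
\[
\frac1V\int_Xv\,D\cF_0(v)=-\|\mathcal Lv\|^2-\ell\int_X|\nabla v|^2\,\Lambda_\omega\chi\;\mu+\frac{n(n-2)\ell}V\int_Xdv\wedge d^cv\wedge\chi\wedge\omega^{n-2}.
\]
Pointwise we have $n(n-1)\,dv\wedge d^cv\wedge\chi\wedge\omega^{n-2}\leq|\nabla v|^2\Lambda_\omega\chi\;\omega^n$. So the right side is at most
\[
-\frac{\ell}{n-1}\int_X|\nabla v|^2\,\Lambda_\omega\chi\;\mu .
\]
Hence $D\cF_0:\mathcal W^3\to\mathcal W^{-1}$ is invertible.

Next we choose $k$ and $\nu$. Give the two summands of $H^0(X,W)$ the $L^2$ inner products defined by metrics on $L$ with curvatures $\chi$ and $\omega$. Let $\nu_k$ be the corresponding Gaussian measure. By the Crofton formula \cite{SZ}, applied to the two independent components of $s$,
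\[
\int[Z_s]\,d\nu_k(s)=\chi_k\wedge\omega_k,
\]
where $\chi_k$ and $\omega_k$ are the pulled back Fubini--Study forms. By Tian's theorem \cite{Tian90}, $\chi_k/k\to\chi$ and $\omega_k/k\to\omega$ uniformly.

The complement of $\cT$ has measure zero. Take smooth cutoff functions $\psi_m\nearrow1$ with compact support in $\cT$. The smooth positive forms $\int[Z_s]\,\psi_m\,d\nu_k$ are bounded above by $\chi_k\wedge\omega_k$ and converge to it in $L^1$, hence in $L^p$. Let $\nu$ be the normalization of $\psi_m\nu_k$. Taking first $k$ and then $m$ large, we make $b$ as small as we like, and we make $2(n-1)b\,\Theta$ as close as we like to $\ell\chi\wedge\omega$ in $L^p$.

The map $\varphi\mapsto e_G(\omega_\varphi)$ is smooth near $0$ and does not depend on $k$. So $\cF_1$ is as close as we like to $\cF_0$ in $C^1$, on a fixed neighborhood of $0$. The inverse function theorem gives $\varphi_1$, and Lemma \ref{lem:reg} shows that it is smooth.
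\end{proof}

\subsection{Solving the coupled equations}

\begin{theorem}\label{thm:main}
Let $\omega$ satisfy \eqref{tw} and let $\varepsilon>0$. Then there are a stable bundle $E$ with trivial determinant, a constant $a>0$, and a smooth solution $(\omega',H)$ of \eqref{KYM} in $c_1(L)$, such that
\[
\|\omega'-\omega\|_{C^0}<\varepsilon,\qquad Q<n\ell+\varepsilon .
\]
\end{theorem}

\begin{proof}
Fix $k$, $\nu$ and $\varphi_1$ as in Proposition \ref{prop:limit}, so that $\omega_1=\omega_{\varphi_1}$ is within $\varepsilon/2$ of $\omega$ and $b\bar e_G<\varepsilon$. Since $\cT$ is connected, the support of $\nu$ lies in a connected open set $K^\circ$ with compact closure $K\subset\cT$. Apply Proposition \ref{prop:glue} to $\omega_1$ and $K$. We decrease $\epsilon$ so that all metrics in $\cU$ are within $\varepsilon/2$ of $\omega_1$. Let $\mathcal B$ be the closed ball of radius $\epsilon$ around $\varphi_1$ in the space of $C^{2,\gamma}$ functions of mean zero.

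\emph{Step 1: choice of the sections.} The evaluation $s\mapsto s(x)\in W_x\simeq\mathbb C^2$ is linear and surjective. So it pushes $\nu$ forward to a measure whose density is bounded uniformly in $x$. The integral of $\lambda(|y|^2+\lambda^2)^{-5/2}$ over $\mathbb C^2$ is finite and independent of $\lambda$. Therefore
\[
\sup_{x\in X}\int\lambda\,\big(|s(x)|_0^2+\lambda^2\big)^{-5/2}\,d\nu(s)\leq C_2
\]
with $C_2$ independent of $\lambda$.

For fixed $\lambda$ the integrand is continuous on $X\times K$. Hence for each small $\lambda$ we can choose $N=N(\lambda)$ and $s_1,\dots,s_N\in K^\circ$ such that
\begin{equation}\label{sample}
\sup_{x\in X}\frac1N\sum_{l=1}^N\lambda\,\big(|s_l(x)|_0^2+\lambda^2\big)^{-5/2}\leq C_2+1,
\end{equation}
and such that the empirical measures of the $s_l$ converge weakly to $\nu$ as $\lambda\to0$. By Lemma \ref{lem:tensor} we can also arrange that $E=\bigotimes_lE_{s_l,\lambda}$ is stable.

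\emph{Step 2: the error is small in $\mathcal W^{-1}$.} For $\varphi\in\mathcal B$ put
\[
\sigma_\lambda(\varphi)=b\Big(\frac1N\sum_{l=1}^Ne_{s_l,\lambda}(\omega_\varphi)-e_G(\omega_\varphi)\Big)\omega_\varphi^n-2n(n-1)\,b\,\Theta\wedge\omega_\varphi^{n-2}.
\]
This form has integral zero, by \eqref{CW} and \eqref{chern}. It depends continuously on $\varphi$, by Proposition \ref{prop:glue} (i). By Proposition \ref{prop:glue} (ii) and \eqref{sample}, it is bounded in $L^\infty$ uniformly in $\lambda$ and $\varphi$.

For a continuous function $f$, the integral $\int_{Z_s}f\omega_\varphi^{n-2}$ is continuous in $s\in K$, uniformly in $\varphi\in\mathcal B$. So Proposition \ref{prop:glue} (iii) and the convergence of the empirical measures give $\int_Xf\sigma_\lambda(\varphi)\to0$ uniformly in $\varphi$. The embedding of $L^\infty$ into $W^{-1,p}$ is compact. We conclude that
\begin{equation}\label{small}
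\sup_{\varphi\in\mathcal B}\|\sigma_\lambda(\varphi)\|_{W^{-1,p}}\longrightarrow0\qquad\text{as }\lambda\to0 .
\end{equation}

\emph{Step 3: the fixed point.} By Proposition \ref{prop:limit}, $\cF_1$ has a continuous local inverse, which maps a neighborhood of $0$ in $\mathcal W^{-1}$ to a neighborhood of $\varphi_1$ in $\mathcal W^3$. Fix $\lambda$ small. By \eqref{small}, the map $\cF_1^{-1}\circ\sigma_\lambda$ is defined on $\mathcal B$ and sends it continuously into a $W^{3,p}$-ball around $\varphi_1$ which is contained in $\mathcal B$. That ball is relatively compact in $C^{2,\gamma}$. By Schauder's fixed point theorem there is $\varphi\in\mathcal B\cap\mathcal W^3$ with $\cF_1(\varphi)=\sigma_\lambda(\varphi)$.

In this equation the terms with $e_G$ and $\Theta$ cancel, and there remains
\[
S_{\omega_\varphi}-\frac bN\sum_{l=1}^Ne_{s_l,\lambda}(\omega_\varphi)=c_1 .
\]
By Lemma \ref{lem:reg}, $\omega'=\omega_\varphi$ and the Hermitian--Einstein metrics on the factors of $E$ are smooth. Let $H$ be their tensor product. By Lemma \ref{lem:tensor}, $(\omega',H)$ solves \eqref{KYM} with $a=b/(Nr^{N-1})$. Its charge is
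\[
Q=b\bar e_G+2n(n-1)\,b\,k^2=b\bar e_G+n\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $\omega\in c_1(L)$ be any K\"ahler metric. As in \cite{Has}, solve $\Delta_\omega u=S_\omega-\bar S$ and put $\chi=\omega+\ell^{-1}dd^cu$. For $\ell$ large, $\chi$ is K\"ahler, and $S_\omega-\ell\Lambda_\omega\chi=\bar S-n\ell$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semi}]
If $(X,L)$ is K-semistable, then \eqref{tw} has a solution for every $\ell>0$, by Theorem \ref{thm:twisted}. Theorem \ref{thm:main} then gives solutions of arbitrarily small charge.

The converse is the easy direction of Sha's comparison between lower bounds for scalar curvature and K-stability \cite{Sha}. Let $\omega_0$ be the K\"ahler metric of a solution of charge $Q$. Then $S_{\omega_0}-\bar S=ae_E-Q$ with $e_E\geq0$. The weak geodesic from $0$ to $u\in\cH$ has $\dot u_0\leq u$. So Theorem \ref{thm:geod} gives
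\[
\cM(u)\geq-\int_X\dot u_0\,(ae_E-Q)\,\mu_0\geq-Q\big(\sup u-\EE(u)\big).
\]
By Theorem \ref{thm:SD}, every test configuration satisfies $\DF\geq\MNA\geq-Q\,J^{\operatorname{NA}}$. If $Q$ can be taken arbitrarily small, then $\DF\geq0$ for all smooth dominating test configurations. This implies K-semistability \cite{SD}.
\end{proof}

\end{document}
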